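\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\f}{\varphi}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Shilnikov problem for typical vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C29, 37C20, 37D05, 34A36}
\keywords{Shilnikov homoclinic orbits, prevalence, hyperbolicity, Newhouse phenomenon, Filippov systems, sliding Shilnikov orbits, regularization}

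\begin{abstract}
We study the dynamics near a typical Shilnikov homoclinic orbit of a smooth $3$D vector field. Homoclinic tangencies are dense among the vector fields with such an orbit, and infinitely many attractors may accumulate on it. We prove that, nevertheless, almost every such vector field, in the sense of prevalence, has a neighborhood of the orbit in which every compact invariant set avoiding the equilibrium is hyperbolic, trajectories are determined by their itineraries, and almost every point escapes. No assumption beyond the Shilnikov condition is made on the eigenvalues. When the orbit is split, the dynamics is hyperbolic for a set of parameters of full density. Finally, we show that smoothing a generic family of Filippov systems with a sliding Shilnikov orbit produces Shilnikov homoclinic orbits, as Novaes and Teixeira expected.
\end{abstract}

\maketitle

\noindent{\bf A homoclinic orbit to a saddle-focus is one of the basic sources of chaos in differential equations. Shilnikov found horseshoes in each of its neighborhoods \cite{S1,S2}. It was later discovered that the remaining trajectories can include tangencies and infinitely many attractors, so that a description valid for all such systems is out of reach. The discontinuous counterpart of this object, the sliding Shilnikov orbit \cite{NT}, is much simpler, because its return map is expanding. Here we show that the smooth case is also simple with probability one: close enough to a typical Shilnikov orbit there are no tangencies and no attractors.}

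\section{Introduction}

Let $F$ be a $C^\infty$ vector field on $\R^3$ with an equilibrium $p$ whose eigenvalues are $\g$ and $-\la\pm i\omega$, where $\g,\la,\omega>0$. The number $\rho=\la/\g$ is the {\it saddle index}. A trajectory $\G$ tending to $p$ in both directions of time is a {\it Shilnikov orbit} if the {\it Shilnikov condition} $\rho<1$ holds. Saddle-foci with a two-dimensional unstable manifold are reduced to this case by reversing time. By the {\it Shilnikov problem} we mean the description of the trajectories that remain near $\overline\G=\G\cup\{p\}$.

Shilnikov \cite{S1,S2} found hyperbolic sets with infinitely many periodic orbits in every neighborhood of $\overline\G$. His construction leaves out the trajectories that pass near the folds of the return map. Ovsyannikov and Shilnikov \cite{OS} showed that these trajectories matter. Among vector fields with a Shilnikov orbit, those with homoclinic tangencies near $\G$ are dense and, for $1/2<\rho<1$, so are those with infinitely many sinks. Infinitely many strange attractors can also coexist \cite{PR,H}. Tangencies bring Newhouse regions \cite{N} and degeneracies of arbitrary order \cite{GST}, and for this reason a complete description is regarded as impossible (see also \cite{GTGN}).

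These results concern density and say nothing about probability. The closest work in the latter direction is that of Homburg \cite{H}. For families that keep the homoclinic orbit and vary $\rho$, he proved that the parameters with infinitely many sinks going {\it twice} around $\G$ have measure zero. He also proved that a large proportion of the points near $\G$ lies outside the basins of nearby attractors. For surface diffeomorphisms near a tangency, Gorodetski and Kaloshin \cite{GK} obtained a probability zero statement for sinks whose number of rounds is suitably restricted. Full density of hyperbolicity at a bifurcation was proved by Palis and Takens \cite{PT} for tangencies of thin horseshoes, and is also known for certain singular cycles \cite{BLMP}, including cycles with a saddle-focus \cite{SM}. We know of no earlier result that controls all the invariant sets near a typical Shilnikov orbit.

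The picture is different for Filippov systems. Novaes and Teixeira \cite{NT} introduced {\it sliding Shilnikov orbits} and proved that infinitely many periodic orbits accumulate on them. The return map is then one-dimensional and expanding. It has a symbolic description \cite{NPV}, and its local invariant set has measure zero \cite{CNP}. Such orbits occur in a predator-prey model \cite{CNG}, and the theory has been extended to Bykov cycles \cite{CS}. Their behavior under smoothing is singled out in \cite{NT} as a major problem. This raises two questions. Does smoothing produce a Shilnikov orbit? Does anything of the simple sliding picture hold for smooth vector fields?

We answer both questions affirmatively. The second answer, which is our main result, applies to almost every smooth vector field with a Shilnikov orbit, whether or not it comes from a Filippov system.

The difficulty is that the return map has infinitely many folds, at distances from $W^s(p)$ that decrease exponentially. A smooth perturbation localized at the $n$-th fold, or at its image, is far too small to move that image off the invariant set. However, a trajectory leaving the fold is pushed away from $W^s(p)$ during its next few returns. We perturb it at the end of this stage, where there is enough room. The trajectories that do not complete the stage are excluded by a Diophantine property of a one-dimensional model and by a second perturbation, which acts on their phase. As in \cite{PT}, the probabilities are small because the relevant Cantor sets are thin. As in \cite{KaH,GK}, the perturbations are drawn from a Hilbert cube.

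Section \ref{sp} fixes the terminology. Section \ref{mr} states Theorem \ref{tA}, on typical Shilnikov orbits, and Theorem \ref{tB}, on their splittings. Both are proved in Section \ref{pf}. Section \ref{sm} treats the smoothing of sliding Shilnikov orbits (Theorem \ref{tC}), and Section \ref{cfd} lists what remains open.

\section{Tame and sliding Shilnikov orbits}\label{sp}

We first name the behavior that will be shown to be typical. A trajectory close to $\overline\G$ makes a certain number of half-turns around $W^u(p)$ each time it passes near $p$. The sequence of these numbers is its {\it itinerary}, and it ends with $\infty$ if the trajectory converges to $p$. The precise way of counting is given in Section \ref{pf}.

\begin{definition}\label{tame}
A Shilnikov orbit $\G$ is {\bf tame} if $\overline\G$ has a compact neighborhood $U$ such that:
\begin{itemize}
\item[$(j)$] every compact invariant subset of $U\setminus\{p\}$ is contained in a hyperbolic set of saddle type which is a suspension of a subshift of finite type;
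\item[$(jj)$] distinct trajectories contained in $U\setminus\overline\G$ have distinct itineraries;
\item[$(jjj)$] Lebesgue almost every point of $U$ leaves $U$, both forward and backward in time.
\end{itemize}
\end{definition}

In particular, $U$ contains no sink, source, strange attractor or non-hyperbolic periodic orbit, and no orbit of tangency between invariant manifolds of periodic orbits.

A {\it splitting} of $\G$ is a smooth family $F_\mu$, with $F_0=F$, such that the signed distance from the returning unstable separatrix to the local stable manifold has nonzero derivative at $\mu=0$. We say that $F_\mu$ is {\it hyperbolic in $U$} if both unstable separatrices of the equilibrium leave $U$, and the trajectories contained in $U$ that do not converge to the equilibrium form a compact hyperbolic set of saddle type.

To give a meaning to ``almost every'', we need perturbations that keep the homoclinic orbit. Fix a smoothly embedded cube $Q\subset\R^3$, with coordinates $(x_1,x_2,x_3)\in[-1,1]^3$.

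\begin{definition}
A Shilnikov orbit $\G$ is in {\bf standard position} if $p\notin Q$, the set $\G\cap Q$ is the axis $\{x_2=x_3=0\}$, and near this axis the sheet of $W^s(p)$ containing $\G$ is the plane $\{x_3=0\}$.
\end{definition}

This is only a normalization. Every Shilnikov orbit is in standard position for suitable, arbitrarily small cubes around any of its points.

We now recall the discontinuous setting, which is used only in Section \ref{sm}. A {\it Filippov system} $Z=(X,Y)$ equals a smooth field $X$ on $\{h>0\}$ and a smooth field $Y$ on $\{h<0\}$, where $0$ is a regular value of the smooth function $h$. On $\Sigma=h^{-1}(0)$, its solutions may have any velocity in the segment $[X,Y]$ (see \cite{Fi}). In the {\it sliding region} $\Sigma^s=\Sigma\cap\{Xh<0<Yh\}$ they follow the {\it sliding vector field}
\[
\widetilde Z=\frac{(Yh)X-(Xh)Y}{Yh-Xh}.
\]

\begin{definition}[\cite{NT}]
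Let $p\in\Sigma^s$ be a hyperbolic unstable focus of $\widetilde Z$. Let $q\in\p\Sigma^s$ be a visible fold-regular point, say $Xh(q)=0$, $X^2h(q)>0$ and $Yh(q)>0$. Suppose that the backward $\widetilde Z$-orbit of $q$ lies in $\Sigma^s$ and tends to $p$, and that the forward $Z$-orbit of $q$ arrives at $p$ in finite time, meeting $\Sigma$ on the way only where $Xh\cdot Yh>0$. The resulting loop is a {\bf sliding Shilnikov orbit}.
\end{definition}

For a smooth family $Z_\mu$ with $Z_0=Z$, let $p_\mu$ be the continuation of $p$. The orbits that leave the fold curve near $q$ land near $p$ on a curve $t\mapsto\varrho_\mu(t)\in\Sigma$, with $\varrho_0(0)=p$. The family is a {\it splitting} if $(t,\mu)\mapsto\varrho_\mu(t)-p_\mu$, written in a chart of $\Sigma$, is a local diffeomorphism at the origin.

\section{Main results}\label{mr}

Our first result says that almost every Shilnikov orbit is tame.

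\begin{mtheorem}\label{tA}
There is a probability measure $\nu$ on the space of $C^\infty$ vector fields supported in $Q$, with compact support inside any prescribed neighborhood of zero, that has the following property. Let $F$ be any $C^\infty$ vector field with a Shilnikov orbit $\G$ in standard position. Then $\G$ is a Shilnikov orbit of $F+V$ in standard position for every $V\in\operatorname{supp}\nu$, and it is tame for $\nu$-almost every $V$.
\end{mtheorem}

The proof occupies Section \ref{pA}.

\begin{remark}
The measure $\nu$ does not depend on $F$. This is the notion of ``almost every'' on which prevalence is based \cite{HSY}. In particular, tame orbits are $C^\infty$-dense among Shilnikov orbits. The perturbations do not change $F$ near $p$, so the result holds separately for every $\rho\in(0,1)$, rational or not. The neighborhood $U$ depends on $F+V$. No uniform choice should be expected, because of the tangencies of \cite{OS} and their persistence \cite{N}.
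\end{remark}

A generic one-parameter family meets a given Shilnikov orbit at an isolated parameter. Our second result describes the nearby parameters.

\begin{mtheorem}\label{tB}
Let $F$, $\G$ and $\nu$ be as in Theorem \ref{tA}. There is $a>0$, depending only on $\rho$, such that the following holds for $\nu$-almost every $V$. For every splitting $F_\mu$ of $\G$ with $F_0=F+V$, there is a compact neighborhood $U$ of $\overline\G$ such that
\[
\operatorname{Leb}\{\mu\in[-\de,\de]:\ F_\mu\text{ is not hyperbolic in }U\}=O(\de^{1+a})\quad\text{as }\de\to0.
\]
\end{mtheorem}

Here Leb is outer Lebesgue measure. The proof is given in Section \ref{pB}.

\begin{remark}
Thus the parameters for which $U$ contains a sink of any period, a strange attractor, a homoclinic tangency or a secondary homoclinic orbit to the equilibrium have, all together, density zero at $\mu=0$.
\end{remark}

\section{Proofs of the main results}\label{pf}

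Both proofs use the return map and a comparison between sequences with the same itinerary, so we begin with these. We use the maximum norm on $\R^2$. The letter $K\ge1$ denotes a fixed large constant, and $C$ denotes constants that may change from line to line. Neither depends on the quantities $\e,\tau,n,b,\mu$ introduced below. Put
\[
\Pi_\e=\{(\theta,z):\ |\theta|\le\e,\ 0\le z\le\e\}.
\]
The next lemma is classical (see \cite{OS,SSTC}). In it, time has been rescaled so that $\omega=1$.

\begin{lemma}\label{ret}
Let $F_\mu$ be a smooth family such that $F_0$ has a Shilnikov orbit. Arbitrarily near $p$ there is a cross-section with coordinates $(\theta,z)$, in which $W^s_{\rm loc}=\{z=0\}$ and the return map $T=(\Theta,H)$ is given, for small $|\theta|$ and small $z>0$, by
\begin{equation}\label{T}
\Theta=z^\rho R_1,\qquad H=z_*+z^\rho(A\sin\f+R_2),\qquad \f=\theta-\g^{-1}\log z.
\end{equation}
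Here $A>0$, $\g$, $\rho$ and $z_*$ depend smoothly on $\mu$, and $z_*(0)=0$. Moreover, $R_1=O(1)$ and $R_2=O(z^\rho)$, and these bounds persist after applying $\p_\theta$ or $z\p_z$. The map $T$ is injective, $|\det DT|$ is comparable to $z^{2\rho-1}$, and $\p_\mu T=(0,z_*')+O(z^\rho|\log z|)$.
\end{lemma}

\begin{proof}
Straighten the local invariant manifolds, in coordinates $(w,z)\in\mathbb C\times\R$, and rescale time so that $\dot z=\g z$ and $\omega=1$. Linearize the focus on $\{z=0\}$. Then make a change, linear in $w$, after which the variational equation along $\{w=0\}$ does not depend on $z$. These changes can be taken as smooth as we wish in $(w,z,\mu)$, and they extend any such choice made for $\mu=0$. After a scaling we have, for $|w|,|z|\le1$,
\[
\dot w=(-\la+i)w+zN(w,z),\qquad\dot z=\g z,
\]
where $N$ is small and vanishes to second order on $\{w=0\}$.

The orbit of $(e^{i\theta},z)$ reaches $\{z=1\}$ at time $t=-\g^{-1}\log z$. The function $W(t')=e^{(\la-i)t'}w(t')$ solves an equation whose right-hand side, together with its derivatives in $W$ and $t$, is $O(e^{-\la t'+\g(t'-t)})$. Since $\g>\la$, the integral of this bound over $[0,t]$ is $O(z^\rho)$. By Gronwall's inequality, the exit point is $z^\rho(e^{i(\theta+t)}+R)$, where $R,\p_\theta R,\p_tR=O(z^\rho)$. A derivative in $\mu$ costs a factor $O(t)$. The Jacobian of this passage has modulus $\rho z^{2\rho-1}(1+o(1))$.

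It remains to compose with the transition along $\G$, which is a local diffeomorphism. We shift $\theta$ so that $w=0$ is sent to $\theta=0$, and we rescale $z$ to absorb the constant phase.
\end{proof}

We extend $T$ continuously to $z=0$. Given $\e$, if the neighborhood $U$ of $\overline\G$ and $|\mu|$ are small, every half-orbit in $U$ that does not tend to the equilibrium crosses $\Pi_\e$ infinitely often, and consecutive crossings are related by $T$. The separatrix in $\{z<0\}$ leaves $U$.

Until Section \ref{pB} we take $\mu=0$. On $\{z>0\}$ we also use the coordinates $(\theta,\f)$. In these coordinates,
\[
\|DT\|\le Kz^\rho,\qquad \p_\f H=z^\rho\big(A(\cos\f-\la\sin\f)+O(z^\rho)\big).
\]
Let $\xi_0\in(0,\pi/2)$ satisfy $\cot\xi_0=\la$, and put
\[
\xi_m=\xi_0+m\pi,\qquad\zeta_m=e^{-\g\pi m},\qquad\ka=\rho^2(1-\rho)/10.
\]
We divide $\Pi_\e\cap\{z>0\}$ into {\it critical strips} and {\it regular strips},
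\[
\CC_m=\{|\f-\xi_m|\le\zeta_m^\ka\},\qquad
\CD_m=\{\xi_m+\zeta_m^\ka<\f<\xi_{m+1}-\zeta_{m+1}^\ka\}.
\]
Both are convex in $(\theta,\f)$, and on both $z$ is comparable to $\zeta_m$. The least index of a nonempty strip tends to infinity as $\e\to0$. The itinerary of a trajectory is the sequence of the integers $\lfloor(\f-\xi_0)/\pi\rfloor$ at its crossings. We have
\begin{equation}\label{adapt}
|\p_\f H|\ge\zeta_m^{\rho+\ka}/K\quad\text{and}\quad\|DT\|\le K\zeta_m^\rho\quad\text{on }\CD_m.
\end{equation}

We write $\Delta$ for the difference between the values of a quantity at two points $P$ and $P'$. Let $P,P'\in\CD_m$ and $r=\zeta_m$. Integrating along the segment between them gives $|\Delta\f|\le Cr^{-\rho-\ka}(|\Delta H|+r^\rho|\Delta\theta|)$. Hence
\begin{equation}\label{one}
\begin{aligned}
|\Delta z|&\le Cr^{1-\rho-\ka}(|\Delta H|+r^\rho|\Delta\theta|),\\
|\Delta\Theta|&\le Cr^{-\ka}(|\Delta H|+r^\rho|\Delta\theta|).
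\end{aligned}
\end{equation}

Now let $P_i=(\theta_i,z_i)$ and $P_i'$ be two sequences in $\Pi_\e$. We say that their {\it discrepancy} is at most $E$ if
\[
|(P_{i+1}-T(P_i))-(P'_{i+1}-T(P'_i))|\le E
\]
wherever both are defined. Suppose that, for $i_0\le i<i_1$, the points $P_i$ and $P_i'$ lie in the same strip $\CD_{m_i}$ and $z_{i+1}\le Kz_i^{\rho/2}$. Put
\[
r_i=\zeta_{m_i},\qquad u_i=|\Delta z_i|,\qquad v_i=r_i^\rho|\Delta\theta_i|,\qquad q_i=u_{i+1}+v_i+E.
\]
By \eqref{one}, $u_i\le Cr_i^{1-\rho-\ka}q_i$ and, if $i+1<i_1$, $v_{i+1}\le Cr_{i+1}^{\rho-2\ka/\rho}q_i$. Both exponents exceed $2\ka$. So, for small $\e$,
\begin{equation}\label{cross}
u_i\le\tfrac14r_i^{2\ka}q_i,\qquad v_{i+1}\le\tfrac14r_{i+1}^{2\ka}q_i.
\end{equation}
We claim that
\begin{equation}\label{green}
q_i\le2\Big(E+v_{i_0}\prod_{i_0<l\le i}r_l^{2\ka}+u_{i_1}\prod_{i<l<i_1}r_l^{2\ka}\Big),\qquad i_0\le i<i_1.
\end{equation}
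Indeed, \eqref{cross} gives $q\le S+\mathcal Lq$. Here $(\mathcal Lq)_i=\frac14r_{i+1}^{2\ka}q_{i+1}+\frac14r_i^{2\ka}q_{i-1}$, with terms out of range omitted, and $S_i=E$, with $v_{i_0}$ added at $i=i_0$ and $u_{i_1}$ added at $i=i_1-1$. The right-hand side $\bar q$ of \eqref{green} satisfies $S\le\bar q/2$ and $\mathcal L\bar q\le\bar q/2$. Since $\mathcal L$ is nonnegative and has norm at most $1/2$, we get $q\le\bar q$.

We shall use finite pieces of itineraries. Given $\tau\in(0,1)$, call a point {\it deep} if $z\le\tau$. The {\it future $\tau$-word} of a sequence at time $j$ is the list $m_j,m_{j+1},\dots$ of the indices of the regular strips containing $P_j,P_{j+1},\dots$. The reading stops just before the first deep point, or as soon as the product of the numbers $\zeta_{m_i}^\ka$ already read is at most $\tau$, whichever comes first. The {\it past $\tau$-word} at time $j$ is read in the same way from $P_{j-1},P_{j-2},\dots$. A word is undefined if, before it stops, the sequence ends or has a non-deep point in a critical strip. Note that a word determines the reason why it stopped.

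\begin{lemma}\label{comp}
Given $s>0$, the following holds for small $\e$ and every $\tau\in(0,1)$.
\begin{itemize}
\item[$(a)$] There are at most $C\tau^{-s}$ different $\tau$-words.
\end{itemize}
Suppose that $T$ satisfies \eqref{adapt} on the strips that meet $\{z>\tau\}$. Consider two sequences with discrepancy at most $E$, each of which satisfies
\begin{equation}\label{grow}
|P_{i+1}|,\ |T(P_i)|\le K\max\{z_i,\tau\}^{\rho/2}.
\end{equation}
\begin{itemize}
\item[$(b)$] If they have the same future $\tau$-word at time $j$, then
\[
|\Delta z_j|\le s(E+|\Delta\theta_j|)+\tau.
\]
\item[$(c)$] If they have the same past $\tau$-word at time $0$, and both $|\Delta z_0|$ and $|H(P_{-1})-H(P'_{-1})|$ are at most $K\tau^{\rho/2}$, then
\[
|\Theta(P_{-1})-\Theta(P'_{-1})|\le sE+C\tau^\ka.
\]
\end{itemize}
\end{lemma}

\begin{proof}
$(a)$ For small $\e$, the sum of $\zeta_m^{\ka s/2}$ over the nonempty strips is at most $1/2$. So the sum of $\prod\zeta_{m_i}^{\ka s/2}$ over all finite lists is at most $2$, and at most $2\tau^{-s/2}$ lists satisfy $\prod\zeta_{m_i}^\ka>\tau$. A word is such a list followed by at most one letter, and that letter is $O(1+|\log\tau|)$.

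$(b)$ If the word is empty, both points are deep and $|\Delta z_j|\le\tau$. Otherwise, let it occupy the times $j\le l<i_1$. By \eqref{cross} and \eqref{green},
\[
u_j\le r_j^{2\ka}(E+|\Delta\theta_j|)+u_{i_1}\prod_{j\le l<i_1}r_l^{2\ka}.
\]
Either the product or $u_{i_1}$ is at most $\tau$.

$(c)$ If the word is empty, use \eqref{grow}. Otherwise, let it occupy the times $i_0\le l<0$. By \eqref{cross} and \eqref{green}, or trivially if $i_0=-1$,
\[
v_{-1}\le r_{-1}^{2\ka}(E+u_0)+|\Delta\theta_{i_0}|\prod_{i_0\le l<0}r_l^{2\ka}.
\]
Since $r_{-1}\ge\tau/C$, the second inequality in \eqref{one} gives
\[
|\Theta(P_{-1})-\Theta(P'_{-1})|\le C\Big(\tau^{\rho/2-\ka}+r_{-1}^\ka E+|\Delta\theta_{i_0}|\prod_{i_0\le l<0}r_l^\ka\Big).
\]
Either the product is at most $\tau$, or both points at time $i_0-1$ are deep. In the latter case $|\Delta\theta_{i_0}|\le2K\tau^{\rho/2}$ by \eqref{grow}.
\end{proof}

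\subsection{Proof of Theorem \ref{tA}}\label{pA}
The proof has four steps.

\smallskip
\noindent{\bf Step 1. A one-dimensional model.} If $\theta$ and $R_2$ are neglected in \eqref{T}, the angle $\f$ evolves by
\[
f(\psi)=\rho\psi-\g^{-1}\log\sin\psi+c,\qquad c=-\g^{-1}\log A,
\]
which is defined where $\sin\psi>0$. The derivative of an iterate with respect to $c$ can vanish. We get around this with the Noetherian argument familiar from multiplicity estimates for polynomial vector fields.

\begin{lemma}\label{dio}
For each integer $k\ge1$ there are $C_k,a_k>0$ with the following property. Let $\rho\in[0,1]$, $\g\in[1/k,k]$, $u\in\R$ and $\de\in(0,1)$. Put $\psi_1=u+c$ and $\psi_{i+1}=f(\psi_i)$. In any interval of length one, the set of $c$ such that, for some $i\le k$, $\psi_i$ is defined and $|\sin\psi_i|\le\de$ has measure at most $C_k\de^{a_k}$.
\end{lemma}

\begin{proof}
We prove such a bound for each $i\le k$ by induction. The case $i=1$ is clear. For $i>1$, put $y_l=\cot\psi_l$ for $l<i$. Derivatives in $c$ satisfy
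\[
\psi_l'=p_l,\qquad y_l'=-(1+y_l^2)p_l,\qquad p_1=1,\qquad p_{l+1}=1+(\rho-\g^{-1}y_l)p_l.
\]
Thus $y$ solves a polynomial differential equation, and each derivative $\psi_i^{(m)}$, $m\ge1$, is a polynomial $G_m(y,\rho,\g^{-1})$.

We claim that the $G_m$ have no common real zero with $\g^{-1}>0$. The formulas above are unchanged if an arbitrary constant is added at each step of the recursion. With suitable constants, any given $y\in\R^{i-1}$ is realized at $c=0$, with $\psi_1,\dots,\psi_{i-1}\in(0,\pi)$. Let $I\ni0$ be the maximal interval on which these functions remain in $(0,\pi)$. It is bounded, because $\psi_1'=1$. If all the $G_m$ vanish at $y$, the analytic function $\psi_i$ is constant on $I$. Then $\psi_1,\dots,\psi_i$ are bounded on $I$ and, by the recursion, so is $\log\sin\psi_l$ for every $l<i$. Hence $\psi_1,\dots,\psi_{i-1}$ stay in a compact subset of $(0,\pi)$. This contradicts the maximality of $I$ and proves the claim.

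By Hilbert's basis theorem, finitely many of the polynomials, $G_1,\dots,G_M$, already have no such common zero. A continuous semialgebraic function on a closed semialgebraic set grows at most polynomially \cite[Section 2.6]{BCR}. Therefore
\[
\max_{m\le M}|G_m|\ge C^{-1}(1+|y|)^{-C},
\]
uniformly for $\rho\in[0,1]$ and $\g\in[1/k,k]$.

Let $\de_1\le1/2$, and cut the given interval into $O(\de_1^{-B})$ pieces of length at most $\de_1^B$, where $B$ is a large constant. Consider a piece containing a point at which $\sin\psi_l>\de_1$ for all $l<i$. By the polynomial equation for $y$, we have $|y|\le2/\de_1$ on the whole piece. So $\psi_i$ is defined there and varies by less than $1$, and $|\psi_i^{(m)}|\ge\de_1^B$ throughout the piece for some $m\le M$.

We use van der Corput's sublevel estimate: if $|\psi^{(m)}|\ge\Lambda$ on an interval, then $\{|\psi|\le\de\}$ has measure at most $C(m)(\de/\Lambda)^{1/m}$ (see \cite{CCW}). Together with the induction hypothesis, it bounds the measure in question by
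\[
C\de_1^{a'}+C\de_1^{-B}(\de\,\de_1^{-B})^{1/M}
\]
for some $a'>0$, provided that $\de\le\de_1^B$. Take for $\de_1$ a small power of $\de$.
\end{proof}

Choose positive integers $g=g(n)$ tending to infinity so slowly that, for large $n$,
\begin{equation}\label{g}
g\le\log\log n\qquad\text{and}\qquad C_g\exp(-a_gn^{1/4})\le n^{-2}.
\end{equation}
This choice does not depend on $F$.

\smallskip
\noindent{\bf Step 2. The measure.} Put
\[
\al_n=e^{-n/g},\qquad\ell_n=e^{-n/g^2},\qquad\hat\al_n=e^{-n^{1/2}},\qquad\hat\ell_n=e^{-n^{1/3}}.
\]
Let $\chi$ be a smooth function with $\chi(t)=0$ for $|t|\le1$ and $\chi(t)=1$ for $|t|\ge2$. Let $\beta\ge0$ be a smooth function supported in the interior of $Q$, with $\beta(0)>0$. For a sequence $b=(b_0,(b_n^1,b_n^2,b_n^3)_{n\ge1})$ with entries in $[-1,1]$, define
\begin{align*}
V_b={}&\beta\Big(b_0x_3+\sum_n\al_n\big[b_n^1\chi(x_3/\ell_n)+b_n^2\chi(x_3/(n\ell_n))\big]\Big)\p_{x_3}\\
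&+\beta\sum_n\hat\al_nb_n^3\,\chi\Big(\sqrt{x_2^2+x_3^2}\big/\hat\ell_n\Big)\p_{x_2}.
\end{align*}
For every $k$, the sequences $\al_n\ell_n^{-k}$ and $\hat\al_n\hat\ell_n^{-k}$ are summable. So $b\mapsto V_b$ is continuous from the Hilbert cube into $C^\infty$. Let $\nu$ be the law of $V_b$ when the entries of $b$ are independent and uniformly distributed. Its support is compact, and it is as small as we wish if $\beta$ is multiplied by a small constant.

Each $V_b$ vanishes on the axis and is tangent to $\{x_3=0\}$. Hence $\G$ is a Shilnikov orbit of $F+V_b$ in standard position. Take the neighborhood of $p$ used in Lemma \ref{ret} disjoint from $Q$, and let $T_b=(\Theta_b,H_b)$ be the return map of $F+V_b$. For large $K$ and small $\e$, it has the following properties.
\begin{itemize}
\item[{\bf (V1)}] $T_b$ has the form \eqref{T}, with $z_*=0$, in the same coordinates for all $b$ and with uniform bounds. The number $\log A$ is a nonconstant affine function of $b_0$ alone. Also, $|H_b|\le K|H_{b'}|$ for all $b,b'$.
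\item[{\bf (V2)}] Let $b,b'$ differ only in the coefficient of the $n$-th term $\chi(x_3/\ell_*)$, where $\ell_*\in\{\ell_n,n\ell_n\}$, and put $d=\al_n|b-b'|$. Then $|T_b-T_{b'}|\le Kd$. Moreover, $T_b=T_{b'}$ where $|H_{b'}|\le\ell_*/K$, and $|H_b-H_{b'}|\ge d/K$ where $H_{b'}\ge K\ell_*$.
\item[{\bf (V3)}] Let $b,b'$ differ only in $b_n^3$, and put $d=\hat\al_n|b-b'|$. Then $|T_b-T_{b'}|\le Kd$. Moreover, $|\Theta_b-\Theta_{b'}|\ge d/K$ where $|T_{b'}|\ge K\hat\ell_n$.
\end{itemize}

To see this, note that only the term with $b_0$ has a nonzero derivative on $\G$. It multiplies the solution of the scalar variational equation for $x_3$ by $\exp(b_0\int\beta\,dt)$. So it multiplies $A$ by this factor and does not change the phase.

Next, the plane and the axis are invariant. By Gronwall's inequality, along the passage of the orbit of $P$ through $Q$, the quantities $|x_3|$ and $|(x_2,x_3)|$ are comparable to their values at the entrance, which do not depend on $b$. They are also comparable to $|H_b(P)|$ and $|T_b(P)|$, respectively. This completes (V1), and shows that the cutoff is identically $0$ or identically $1$ along the passage in the cases listed.

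Finally, the derivative of $T_b$ with respect to a coefficient is the integral, along the orbit, of the corresponding field carried to the section by the linearized flow. Along $\G$, the vector $\p_{x_3}$ is transverse to $W^s(p)$, so its image has a nonzero $z$-component of constant sign. The vector $\p_{x_2}$ is tangent to $W^s(p)$ and transverse to $\G$, so its image has a nonzero $\theta$-component of constant sign. By compactness, the same holds near $\G$, uniformly in $b$. This gives (V2) and (V3).

\smallskip
\noindent{\bf Step 3. Long pseudo-orbits avoid the critical strips.} Put
\[
\eta_n=\zeta_n^{\rho+\ka/2},\qquad L=(1-\rho)^{-3/2}.
\]
A {\it collision of order $n$} for $T$ in $\Pi_\e$ is a finite sequence $(P_i)$ in $\Pi_\e$, indexed by an interval of integers containing $0$, such that
\[
|P_{i+1}-T(P_i)|\le\eta_n,\qquad P_0\in\CC_n,\qquad\prod_{i<0}z_i\le\zeta_n^{1/2},\qquad\prod_{i\ge0}z_i\le\zeta_n^L.
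\]

\begin{proposition}\label{main}
For almost every $b$ there is $\e>0$ such that $T_b$ has no collisions in $\Pi_\e$.
\end{proposition}

\begin{proof}
Fix $s=\min\{\ka/8,1/(8K^2)\}$, and take $\e$ small enough for Lemma \ref{comp}. Let $\CE_n$ be the Borel set of those $b$ for which $T_b$ has a collision of order $n$ in $\Pi_\e$, but none of smaller order. We prove that
\begin{equation}\label{goal}
\operatorname{Prob}(\CE_n)\le Cn^{-2}\qquad\text{for }n\ge n_0,
\end{equation}
with $C$ and $n_0$ independent of $\e$. The least possible order tends to infinity as $\e\to0$, so \eqref{goal} implies the proposition.

We drop the index $n$ from $\zeta,\eta,\al,\ell,\hat\al,\hat\ell$, and put $\sigma=e^{-n^{2/3}}$. For large $n$, each of the numbers
\[
\zeta,\quad\al,\quad\ell,\quad\sigma^g,\quad\sigma,\quad\hat\al,\quad\hat\ell,\quad e^{-gn^{1/4}}
\]
is smaller than any fixed power of the next one. Let $b\in\CE_n$, and let $(P_i)$ be a collision of order $n$.

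\smallskip
{\it The first returns.} Since $L>1$, the point $P_1$ exists. Since $z_1\ge0$ and $\eta=o(\zeta^\rho)$, we have $\sin\xi_n>0$. Let $j\ge1$ be the first index such that
\[
z_j\ge n^2\ell\qquad\text{or}\qquad\sin\f_j<\sigma.
\]
From \eqref{T} we obtain, by induction on $0\le i<j$, that $z_i\ge z_0$ and
\begin{equation}\label{desc}
\begin{gathered}
z_{i+1}=Az_i^\rho\sin\f_i\,(1+O(\sigma)),\qquad\theta_{i+1}=O(\sigma),\\
z_{i+1}\ge\sigma z_i^\rho/C\ge z_i^{(1+\rho)/2}.
\end{gathered}
\end{equation}
Here we used $z_i<n^2\ell$ and $\eta/z_i^\rho\le C\zeta^{\ka/2}$. Because $((1+\rho)/2)^g=o(g^{-2})$, the last inequality shows that this stage lasts at most $g$ steps. The preceding inequality gives
\begin{equation}\label{prod}
\prod_{0\le l\le i}z_l\ge\zeta^{1/(1-\rho)}e^{-o(n)}\qquad\text{for }i\le j.
\end{equation}
As $L>1/(1-\rho)$, the sequence cannot end during this stage. So $j$ is well defined, $j\le g$, and $P_{j+1}$ exists.

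\smallskip
{\it The words are defined.} Let $\tau$ be $\al^{2/\ka}$ or $\hat\al^{2/\ka}$, so that $\tau=e^{-o(n)}$. Consider the past $\tau$-word at time $0$, or the future $\tau$-word at a time between $1$ and $j$. The non-deep points examined while reading it have heights whose product is at least $\tau^C=e^{-o(n)}$. By \eqref{prod} and the definition of a collision, the sequence does not end during the reading. For the same reason, at each such point $P_i$ both $\prod_{l<i}z_l$ and $\prod_{l\ge i}z_l$ are at most $e^{-n/C}$. If $P_i\in\CC_m$, then $m=o(n)$, because $z_i>\tau$. Shifting the indices would then give a collision of order $m<n$, contrary to $b\in\CE_n$. So these words are defined.

Below we compare a collision for $b$ with a collision for $b'$, always using $T=T_b$. Condition \eqref{grow} holds for both. By (V1), the numbers $z_0$, $z_0'$, $|H_b(P_{-1})|$ and $|H_b(P'_{-1})|$ are $O(\eta)$, so the additional hypotheses of Lemma \ref{comp}$(c)$ also hold. In the situations (V2) and (V3), the discrepancy is at most $E=Kd+2\eta$.

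If $z_j<n^2\ell$, we say that the collision {\it stalls}. In that case $z_{j+1}\ge0$ forces $|\sin\f_j|\le\sigma$, and \eqref{desc} gives
\begin{equation}\label{stall}
\f_1=f(\xi_n)-\rho\theta_0+O(\sigma),\qquad\f_{i+1}=f(\f_i)+O(\sigma)\quad(1\le i<j).
\end{equation}
There are three cases.

\smallskip
{\it Case 1: the collision stalls and $|\theta_0|\le n\hat\ell$.} Let $\psi_1=f(\xi_n)$ and $\psi_{i+1}=f(\psi_i)$. By (V1), Lemma \ref{dio} and \eqref{g}, outside a set of $b_0$ of measure $O(n^{-2})$ we have $|\sin\psi_i|>e^{-n^{1/4}}$ whenever $i\le g$ and $\psi_i$ is defined. For such $b_0$, we use \eqref{stall} and $|f'|\le C/\sin$. By induction, $\psi_i$ is defined for $i\le j$, and
\[
|\f_i-\psi_i|\le n\hat\ell\,(Ce^{n^{1/4}})^i=o(e^{-n^{1/4}}).
\]
At $i=j$ this contradicts $|\sin\f_j|\le\sigma$. So Case 1 has probability $O(n^{-2})$.

\smallskip
{\it Case 2: the collision stalls and $|\theta_0|>n\hat\ell$.} Take $\tau=\hat\al^{2/\ka}$. The {\it type} of the collision consists of $j$, the intervals of monotonicity of $f$ containing $\f_1,\dots,\f_{j-1}$, the multiple of $\pi$ nearest to $\f_j$, and the past $\tau$-word at time $0$. There are at most $Cg(Cn)^g\hat\al^{-1/4}$ types.

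Suppose that $b,b'\in\CE_n$ differ only in $b_n^3$ and have collisions of the same type. The map $f$ is the same for both. Since $f''\ge1/\g$, we have $|f(\psi)-f(\psi')|\ge|\psi-\psi'|^2/(2\g)$ on each interval of monotonicity. Starting from $|\Delta\f_j|\le C\sigma$ and going backward in \eqref{stall}, we get
\[
|\Delta\theta_0|\le C\sigma^{2^{-g}}\le\hat\al^2,
\]
where we used $2^g\le\log n$. On the other hand,
\[
\Delta\theta_0=[\Theta_b(P_{-1})-\Theta_b(P'_{-1})]+[\Theta_b(P'_{-1})-\Theta_{b'}(P'_{-1})]+O(\eta).
\]
By Lemma \ref{comp}$(c)$, the first bracket has modulus at most $sKd+C\hat\al^2$. By (V3), the second has modulus at least $d/K$, because $|T_{b'}(P'_{-1})|\ge n\hat\ell-\eta\ge K\hat\ell$. Hence $d\le C\hat\al^2$, that is, $|b-b'|\le C\hat\al$.

The set of $b\in\CE_n$ with a collision of a given type is a projection of a Borel set, and so it is measurable. By Fubini's theorem, its probability is at most $C\hat\al$. Summing over the types, Case 2 has probability at most $Cg(Cn)^g\hat\al^{3/4}=O(n^{-2})$.

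\smallskip
{\it Case 3: $z_j\ge n^2\ell$.} By \eqref{desc}, $z_{i+1}>n^2z_i$ for $0\le i<j$. So $z_0,\dots,z_j$ cannot meet both of the disjoint intervals $[\ell_*/(2K),2K\ell_*]$, where $\ell_*\in\{\ell,n\ell\}$. Hence there are such an $\ell_*$ and an index $1\le k\le j$ with
\[
z_i<\ell_*/(2K)\quad(0\le i<k),\qquad z_k>2K\ell_*.
\]
Take $\tau=\al^{2/\ka}$. The type now consists of $\ell_*$, $k$, the past $\tau$-word at time $0$ and the future $\tau$-word at time $k$. There are at most $Cg\al^{-1/2}$ types.

Suppose that $b,b'\in\CE_n$ have collisions of the same type and differ only in the coefficient associated with $\ell_*$. Put $D_i=|\Delta\theta_i|+|\Delta\f_i|$. By Lemma \ref{comp}$(c)$, and since $P_0,P_0'\in\CC_n$,
\[
D_0\le C(d+\al^2).
\]
For $0\le i<k-1$, (V2) gives $T_b(P_i')=T_{b'}(P_i')$. In the coordinates $(\theta,\f)$, on both source and target, $T_b$ has Lipschitz constant at most $C/\sigma$ within distance $\sigma/2$ of $P_i$. An error of size $\eta$ changes these coordinates of the image by at most $C\zeta^{\ka/2}/\sigma$. So, by induction,
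\[
D_i\le(C/\sigma)^{i+1}(d+\al^2)<\sigma/2\qquad(0\le i<k).
\]
Since $z_{k-1}\le n\ell$, it follows that
\[
|T_b(P_{k-1})-T_b(P'_{k-1})|\le C(n\ell)^\rho(C/\sigma)^g(d+\al^2)\le s(d+\al^2).
\]
At this last step the perturbation acts in full. By (V2),
\[
|\Delta z_k|\ge d/K-sd-C\al^2,\qquad|\Delta\theta_k|\le(K+1)d+C\al^2.
\]
But Lemma \ref{comp}$(b)$ gives $|\Delta z_k|\le s(2K+1)d+C\al^2$. By the choice of $s$, we conclude that $d\le C\al^2$, that is, $|b-b'|\le C\al$. As before, Case 3 has probability at most $Cg\al^{1/2}=O(n^{-2})$. This proves \eqref{goal}.
\end{proof}

\noindent{\bf Step 4. Absence of collisions implies tameness.} Suppose that $T=T_b$ has no collisions in $\Pi_\e$. This remains true if $\e$ is decreased, so we may use Lemma \ref{comp} with $s<\ka$. No bi-infinite orbit in $\Pi_\e$ meets a critical strip, since a long segment of it would be a collision.

For two trajectories with the same itinerary, apply \eqref{green} with $E=0$ and let $i_0\to-\infty$. If the itinerary ends with $\infty$, take $i_1$ to be its last time, so that $u_{i_1}=0$. Otherwise, let $i_1\to\infty$. We obtain $q_i=0$, which proves $(jj)$.

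The inequalities \eqref{cross} also hold for tangent vectors along such orbits, with $E=0$, $u=|dz|$ and $v=\zeta_m^\rho|d\theta|$ on $\CD_m$. They give
\begin{equation}\label{cones}
\begin{aligned}
v_i\le u_i\ &\Longrightarrow\ u_{i+1}\ge3u_i\ \text{ and }\ v_{i+1}\le u_{i+1}/3,\\
u_{i+1}\le v_{i+1}\ &\Longrightarrow\ v_i\ge3v_{i+1}\ \text{ and }\ u_i\le v_i/3.
\end{aligned}
\end{equation}
This is the cone criterion for hyperbolicity of saddle type.

Choose $N$ so large that the bi-infinite orbits with all symbols at least $N$ lie in the interior of $\Pi_\e$. Let $\Lambda_n$ be the union of the bi-infinite orbits with all symbols in $[N,n]$. It is compact, because a limit of such orbits also avoids the critical strips. It is the maximal invariant set in the interior of $\CD_N\cup\dots\cup\CD_n$. It is hyperbolic by \eqref{cones}, and totally disconnected by $(jj)$. A hyperbolic set with these properties is conjugate to a subshift of finite type \cite[Section 18.7]{KH}. If $U$ is small, every compact invariant subset of $U\setminus\{p\}$ has symbols in some interval $[N,n]$, and so it lies in the suspension of $\Lambda_n$. This proves $(j)$.

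For $(jjj)$, we may discard $W^s(p)$ and $W^u(p)$, which have zero volume. It then suffices to show that the points with an infinite forward or backward orbit in $\Pi_\e\cap\{z>0\}$ have zero area. By Lemma \ref{ret}, in the coordinates $(\theta,z)$ and for small $\e$,
\[
z\le|\det DT|\le z^{-(1-\rho)^2}.
\]
Suppose that $P$ has an infinite forward orbit and $T^i(P)\in\CC_n$. Since there are no collisions, the heights of $P,\dots,T^{i-1}(P)$ have product greater than $\zeta_n^{1/2}$. So $i\le Cn$ and $|\det DT^i(P)|\ge\zeta_n^{1/2}$. As $\CC_n$ has area $O(\zeta_n)$ and $T$ is injective, these points fill an area $O(n\zeta_n^{1/2})$.

Similarly, if $P$ has an infinite backward orbit and $T^{-i}(P)\in\CC_n$, then $i\le Cn$, and the Jacobian of $T^i$ at $T^{-i}(P)$ is at most $\zeta_n^{-L(1-\rho)^2}$. These points fill an area $O(n\zeta_n^{1-\sqrt{1-\rho}})$.

Both bounds are summable in $n$. By the Borel--Cantelli lemma, almost every half-orbit under consideration is eventually contained in the regular strips. By Lemma \ref{comp}$(a,b)$, the points whose forward orbit lies in the regular strips meet each line $\theta=\mathrm{const}$ in a set covered by $C\tau^{-s}$ intervals of length $\tau$. By Lemma \ref{comp}$(a,c)$, those whose backward orbit lies in the regular strips meet each line $z=\mathrm{const}$ in a set covered by $C\tau^{-s}$ intervals of length $C\tau^\ka$. Letting $\tau\to0$, we see that both sets have zero area, and so do their iterates. This proves $(jjj)$ and, with Proposition \ref{main}, Theorem \ref{tA}. \qed

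\subsection{Proof of Theorem \ref{tB}}\label{pB}

Take $V=V_b$ with $b$ as in Proposition \ref{main}. From now on, $T_\mu=(\Theta_\mu,H_\mu)$ denotes the return map of the splitting $F_\mu$. Reparametrize the family so that $z_*(\mu)=\mu$. The strips and the numbers $\rho,\ka,\zeta_m,\eta_m$ are those of $\mu=0$. Define $a\in(0,1/4)$ by
\[
1+2a=\frac{\rho+\ka}{\rho+\ka/2},
\]
and put $s=a\rho/10$. Take $\e$ so small that $T_0$ has no collisions in $\Pi_\e$, Lemma \ref{comp} applies, and
\begin{equation}\label{dmu}
|\p_\mu T_\mu-(0,1)|\le1/2\qquad\text{on }\Pi_\e.
\end{equation}

Let $M>0$ be small, and consider $M\le|\mu|\le2M$. Let $n_1$ be the least integer with $\zeta_{n_1}^\rho\le M^{3/2}$. On the strips of index at most $n_1+1$, we have $|\mu\log z|=O(z^{\rho/2})$. As $\rho/2>\ka$, it follows from \eqref{T} that $T_\mu$ satisfies \eqref{adapt} and $\|DT_\mu\|\le Kz^\rho$ on those strips.

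A {\it $\mu$-orbit} is an orbit of $T_\mu$ in $\Pi_\e$ which is either bi-infinite, or starts at $(0,0)$ and is infinite in the future. Call $\mu$ {\it exceptional} if some $\mu$-orbit meets a critical strip or the set $\{z\le\zeta_{n_1}\}$.

If $\mu$ is not exceptional, no $\mu$-orbit starts at $(0,0)$, so the returning separatrix leaves $U$. The bi-infinite orbits form a compact set contained in finitely many regular strips. They satisfy $z_{i+1}\le Kz_i^{\rho/2}$, and so \eqref{cones} holds. Hence $F_\mu$ is hyperbolic in $U$. It remains to estimate the measure of the exceptional parameters.

Let $\mu$ be exceptional. Let $n$ be the least index $m<n_1$ such that some $\mu$-orbit meets $\CC_m$, or put $n=n_1$ if there is none. Let $\tau=K_1\zeta_n$, where the constant $K_1\ge1$ is such that all the strips $\CC_m$ with $m\ge n$ lie in $\{z\le\tau\}$. Then no $\mu$-orbit has a non-deep point in a critical strip. Also $2M\le\tau^{\rho/2}$, so \eqref{grow} holds.

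Choose a $\mu$-orbit with $P_0\in\CC_n$ if $n<n_1$, or with $z_0\le\tau$ if $n=n_1$. By \eqref{dmu}, it satisfies $|P_{i+1}-T_0(P_i)|\le4M$. If $n<n_1$, the absence of collisions for $T_0$ therefore forces $\eta_n<4M$. This inequality is obvious if $n=n_1$. In both cases,
\begin{equation}\label{tau}
\tau\le\tau^{\rho+\ka}\le CM^{1+2a}.
\end{equation}
The {\it type} of $\mu$ consists of $n$, the future $\tau$-word of the chosen orbit at time $1$ and, if $n<n_1$, its past $\tau$-word at time $0$. These words are defined, since a $\mu$-orbit can only start at a deep point. As $\tau^\rho\ge M^{3/2}/C$, there are at most $C|\log M|\,M^{-3s/\rho}\le CM^{-a}$ types.

Let $\mu$ and $\mu'$ have the same type, and put $d=|\mu-\mu'|$. With respect to $T_\mu$, the two chosen orbits have discrepancy at most $2d$. We claim that
\[
|T_\mu(P_0)-T_\mu(P_0')|\le CM^{1+2a}.
\]
If $n=n_1$, both images are within $CM^{3/2}$ of $(0,\mu)$. If $n<n_1$, then $|\Delta z_0|\le\tau$ and $|H_\mu(P_{-1})-H_\mu(P'_{-1})|\le\tau+2d$. So Lemma \ref{comp}$(c)$ gives $|\Delta\theta_0|\le C(d+\tau^\ka)\le C\tau^\ka$. Also $|\Delta\f_0|\le2\tau^\ka$, and $\|DT_\mu\|\le C\tau^\rho$ on $\CC_n$. The claim now follows from \eqref{tau}.

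Combining the claim with \eqref{dmu}, we get
\[
|\Delta z_1|\ge d/2-CM^{1+2a},\qquad|\Delta\theta_1|\le d/2+CM^{1+2a}.
\]
On the other hand, Lemma \ref{comp}$(b)$ and \eqref{tau} give $|\Delta z_1|\le3sd+CM^{1+2a}$. Hence $d\le CM^{1+2a}$. So the exceptional parameters with $M\le|\mu|\le2M$ are covered by $CM^{-a}$ intervals of length $CM^{1+2a}$. Summing over $M=2^{-k}\de$, $k\ge1$, finishes the proof. \qed

\section{Smoothing a sliding Shilnikov orbit}\label{sm}

We return to the question of \cite[Section 6]{NT}. Let $\phi$ be a $C^\infty$ function with $\phi(v)=\pm1$ for $\pm v\ge1$ and $\phi'>0$ on $(-1,1)$. The Sotomayor--Teixeira regularization \cite{ST} of $Z_\mu=(X_\mu,Y_\mu)$ is
\[
Z_\mu^\de=\frac{X_\mu+Y_\mu}2+\phi\Big(\frac h\de\Big)\frac{X_\mu-Y_\mu}2,\qquad\de>0.
\]
To our knowledge, the question had been examined only for a particular system, in an early preprint version of \cite{NT}.

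\begin{mtheorem}\label{tC}
Let $Z_\mu$ be a splitting of a sliding Shilnikov orbit $\G_0$. For every small $\de>0$ there is a parameter $\mu(\de)$, tending to $0$ with $\de$, such that:
\begin{itemize}
\item[$(a)$] the time reversal of $Z^\de_{\mu(\de)}$ has a Shilnikov orbit $\G^\de$ with saddle index $O(\de)$, and $\overline{\G^\de}\to\overline{\G_0}$ in the Hausdorff metric;
\item[$(b)$] $\G^\de$ becomes tame after an arbitrarily $C^\infty$-small perturbation supported away from $\Sigma$.
\end{itemize}
\end{mtheorem}

\begin{proof}
Assume that $\G_0$ arrives at $p$ from $\{h>0\}$; the other case is symmetric. Use coordinates $(x,h)$ near $p$, with $x\in\Sigma$, and put $v=h/\de$. Then $Z_\mu^\de$ is a slow-fast system with fast equation
\[
2\de\dot v=X_\mu h+Y_\mu h+\phi(v)(X_\mu h-Y_\mu h).
\]
For $\de=0$, the right-hand side has a unique zero $v_0(x,\mu)\in(-1,1)$, and its $v$-derivative there is negative. The reduced flow is that of $\widetilde Z_\mu$.

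Let $D\subset\Sigma^s$ be a small disc around $p$ bounded by a level curve of a quadratic Lyapunov function of the focus. By Fenichel's theorem \cite{Fe}, $Z_\mu^\de$ has a locally invariant graph over $D$, on which the vector field is $C^1$-close to $\widetilde Z_\mu$. So this graph contains an unstable focus $p_\mu^\de$ and lies in its unstable manifold. The third eigenvalue of $p_\mu^\de$ is negative, of order $1/\de$. After time reversal, the saddle index is therefore $O(\de)$.

The local stable manifold of $p_\mu^\de$ is its fast fiber. Since the fast equation has no other zero, this manifold continues up to $\{h=\de\}$. It meets that surface at a point whose $x$-coordinate $S^\de(\mu)=p_\mu+O(\de)$ is continuous in $\mu$.

Take a short arc of $\p D$ around $\G_0\cap\p D$. Parametrize it by $t$ so that the $Z_\mu$-orbit of the point $t$ lands at $\varrho_\mu(t)$, and lift it to the invariant graph. Every limit of solutions of $Z_\mu^\de$, as $\de\to0$, is a Filippov solution \cite[\S\S7--8]{Fi}. Forward Filippov solutions are unique in any region where, at each point of $\Sigma$, either $Yh>0$ or $Xh<0$ \cite[\S10]{Fi}. This condition holds near $\G_0$, including at the fold. Hence the $Z_\mu^\de$-orbits of the lifted arc converge to the corresponding $Z_\mu$-orbits, uniformly in $(t,\mu)$ and on bounded time intervals.

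On their final approach to $p$, these orbits follow $X_\mu$, which is transverse to the level sets of $h$. So they reach $\{h=\de\}$ at points whose $x$-coordinates $\varrho_\mu^\de(t)$ are continuous in $(t,\mu)$ and converge uniformly to $\varrho_\mu(t)$. Thus the continuous maps
\[
(t,\mu)\longmapsto\varrho_\mu^\de(t)-S^\de(\mu)
\]
converge uniformly to a local diffeomorphism that vanishes at the origin. By invariance of the Brouwer degree, they have zeros $(t(\de),\mu(\de))\to(0,0)$. Each zero gives a homoclinic orbit of $p^\de_{\mu(\de)}$, and these orbits converge to $\G_0$ by construction. This proves $(a)$.

For $(b)$, apply Theorem \ref{tA} with a small cube $Q$ around a point of $\G^\de\setminus\Sigma$.
\end{proof}

\section{Conclusions and further directions}\label{cfd}

The tangencies and attractors that can accumulate on a Shilnikov orbit are dense phenomena, but Theorem \ref{tA} shows that they have probability zero. Theorem \ref{tB} shows that, near a typical orbit, they are also rare in every splitting. Theorem \ref{tC} shows that sliding Shilnikov orbits are limits of smooth ones, which can be taken tame.

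Our proof uses infinitely many parameters, and its perturbations are not analytic. It does not decide whether almost every member of a {\it given} finite-parameter family of Shilnikov orbits is tame. The most natural case is a one-parameter family with strictly monotone saddle index. This seems to require a version of Lemma \ref{dio} with good constants for $k$ of order $\log n$.

It would also be interesting to treat saddle-foci in higher dimensions, bifocal homoclinic orbits and Bykov cycles, whose return maps likewise can have infinitely many folds.

\begin{thebibliography}{99}

\bibitem{BLMP} R. Bam\'on, R. Labarca, R. Ma\~n\'e and M. J. Pac\'ifico, The explosion of singular cycles, {\it Publ. Math. IH\'ES} 78 (1993), 207--232.

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, {\it Real Algebraic Geometry}, Springer, 1998.

\bibitem{CCW} A. Carbery, M. Christ and J. Wright, Multidimensional van der Corput and sublevel set estimates, {\it J. Amer. Math. Soc.} 12 (1999), 981--1015.

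\bibitem{CNG} T. Carvalho, D. D. Novaes and L. F. Gon\c{c}alves, Sliding Shilnikov connection in Filippov-type predator-prey model, arXiv:1809.02060.

\bibitem{CNP} M. G. C. Cunha, D. D. Novaes and G. Ponce, On the Hausdorff dimension and Cantor set structure of sliding Shilnikov invariant sets, arXiv:2312.10720.

\bibitem{CS} M. G. C. Cunha and P. R. da Silva, On Bykov cycles in Filippov systems, arXiv:2611.01971.

\bibitem{Fe} N. Fenichel, Geometric singular perturbation theory for ordinary differential equations, {\it J. Differential Equations} 31 (1979), 53--98.

\bibitem{Fi} A. F. Filippov, {\it Differential Equations with Discontinuous Righthand Sides}, Kluwer, 1988.

\bibitem{GST} S. V. Gonchenko, L. P. Shilnikov and D. V. Turaev, On models with non-rough Poincar\'e homoclinic curves, {\it Physica D} 62 (1993), 1--14.

\bibitem{GTGN} S. V. Gonchenko, D. V. Turaev, P. Gaspard and G. Nicolis, Complexity in the bifurcation structure of homoclinic loops to a saddle-focus, {\it Nonlinearity} 10 (1997), 409--423.

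\bibitem{GK} A. Gorodetski and V. Kaloshin, How often surface diffeomorphisms have infinitely many sinks and hyperbolicity of periodic points near a homoclinic tangency, {\it Adv. Math.} 208 (2007), 710--797.

\bibitem{H} A. J. Homburg, Periodic attractors, strange attractors and hyperbolic dynamics near homoclinic orbits to saddle-focus equilibria, {\it Nonlinearity} 15 (2002), 1029--1050.

\bibitem{HSY} B. R. Hunt, T. Sauer and J. A. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, {\it Bull. Amer. Math. Soc.} 27 (1992), 217--238.

\bibitem{KaH} V. Kaloshin and B. R. Hunt, Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I, {\it Ann. of Math.} 165 (2007), 89--170.

\bibitem{KH} A. Katok and B. Hasselblatt, {\it Introduction to the Modern Theory of Dynamical Systems}, Cambridge University Press, 1995.

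\bibitem{N} S. E. Newhouse, The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms, {\it Publ. Math. IH\'ES} 50 (1979), 101--151.

\bibitem{NPV} D. D. Novaes, G. Ponce and R. Var\~ao, Chaos induced by sliding phenomena in Filippov systems, arXiv:1609.02643.

\bibitem{NT} D. D. Novaes and M. A. Teixeira, Shilnikov problem in Filippov dynamical systems, arXiv:1504.02425.

\bibitem{OS} I. M. Ovsyannikov and L. P. Shilnikov, On systems with a saddle-focus homoclinic curve, {\it Mat. Sb.} 130(172) (1986), 552--570.

\bibitem{PT} J. Palis and F. Takens, Hyperbolicity and the creation of homoclinic orbits, {\it Ann. of Math.} 125 (1987), 337--374.

\bibitem{PR} A. Pumari\~no and J. A. Rodr\'iguez, {\it Coexistence and Persistence of Strange Attractors}, Lecture Notes in Math. 1658, Springer, 1997.

\bibitem{SM} B. San Mart\'in, Saddle-focus singular cycles and prevalence of hyperbolicity, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 15 (1998), 623--649.

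\bibitem{S1} L. P. Shilnikov, A case of the existence of a countable number of periodic motions, {\it Soviet Math. Dokl.} 6 (1965), 163--166.

\bibitem{S2} L. P. Shilnikov, A contribution to the problem of the structure of an extended neighborhood of a rough equilibrium state of saddle-focus type, {\it Math. USSR-Sb.} 10 (1970), 91--102.

\bibitem{SSTC} L. P. Shilnikov, A. L. Shilnikov, D. V. Turaev and L. O. Chua, {\it Methods of Qualitative Theory in Nonlinear Dynamics}, Parts I and II, World Scientific, 1998 and 2001.

\bibitem{ST} J. Sotomayor and M. A. Teixeira, Regularization of discontinuous vector fields, in {\it International Conference on Differential Equations (Lisboa, 1995)}, World Scientific, 1998, 207--223.

\end{thebibliography}

\end{document}
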